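\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage{a4wide}

\setlist[enumerate]{label=\textup{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Wr}{\mathbin{\mathrm{Wr}}}

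\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Symfin}{Sym_{fin}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\F}{F}

\numberwithin{equation}{section}

\begin{document}

\title{Higman embeddings with prescribed normal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every recursively presented group $G$ embeds in a finitely presented group $\Gamma$ with exactly one more normal subgroup: intersection with $G$ is a bijection from the proper normal subgroups of $\Gamma$ to the normal subgroups of $G$. The extra normal subgroup cannot be avoided in general. More generally, if $K$ is the kernel of a computable action of $G$, then the proper normal subgroups of $\Gamma$ can be made to correspond to the normal subgroups of $G$ contained in $K$. This is a common generalization of Higman's embedding theorem and the recently proved Boone--Higman conjecture, which is the case $K=\{1\}$. The proof uses a Thompson-like group built from a self-similar version of Houghton's groups, and it includes a new proof of the Boone--Higman conjecture.
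\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

By Higman's theorem \cite{higman61}, every recursively presented group $G$ embeds in a finitely presented group $\Gamma$. The theorem gives no information about the normal subgroups of $\Gamma$, and the amalgams and HNN extensions in its proof create a great many of them. Boone and Higman \cite{boone74} asked whether $\Gamma$ can be taken to be simple when $G$ has solvable word problem. In this paper we show that both statements are instances of one theorem, which prescribes the entire lattice of normal subgroups of $\Gamma$.

Let us fix some terminology. A \emph{recursively presented} group has a finite or countably infinite list of generators and a recursively enumerable set of defining relators. An action of such a group on a non-empty decidable set $Y$ is \emph{computable} if one can compute $wy$ from a word $w$ and a point $y\in Y$. Following \cite{zaremsky24,ffwz}, an action of a group $\Gamma$ is of \emph{type~[A]} if $\Gamma$ is finitely presented, point stabilizers are finitely generated, and there are finitely many orbits of pairs. It is of \emph{type~(A)} if it is also faithful. Here is our main result.

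\begin{maintheorem}\label{thrm:main}
Let $G$ be a recursively presented group acting computably on a set $Y$, with kernel $K$. Then $G$ embeds in a finitely presented group $\Gamma$ such that $M\mapsto M\cap G$ is a bijection
\[
\{\text{proper normal subgroups of }\Gamma\}\longrightarrow\{\text{normal subgroups of $G$ contained in $K$}\}\text{.}
\]
Moreover, the action of $G$ on $Y$ extends to a highly transitive action of $\Gamma$ of type~[A] on a larger set, whose kernel is the largest proper normal subgroup of $\Gamma$.
\end{maintheorem}

The bijection preserves intersections, so it is an isomorphism of lattices, and its inverse is given by normal closure. Applying the theorem to the trivial action, we get a refinement of Higman's theorem with no additional hypotheses.

\begin{maincorollary}\label{cor:higman}
Every recursively presented group $G$ embeds in a finitely presented group $\Gamma$ such that $M\mapsto M\cap G$ is a bijection from the proper normal subgroups of $\Gamma$ to the normal subgroups of $G$. \qed
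\end{maincorollary}

Thus finite presentability can always be achieved at the cost of a single new normal subgroup. Proposition~\ref{prop:sharp} shows that this is optimal. For general $K$, the theorem gives an algebraic characterization of solvability of the word problem in $G/K$.

\begin{maincorollary}\label{cor:bh}
Let $G$ be a finitely generated group, and $K$ a normal subgroup such that the set of words representing elements of $K$ is recursively enumerable. The following are equivalent.
\begin{enumerate}
\item $G$ is recursively presented and $G/K$ has solvable word problem.
\item $G$ embeds in a finitely presented group whose proper normal subgroups correspond bijectively, by intersection, to the normal subgroups of $G$ contained in $K$.
\end{enumerate}
\end{maincorollary}

\medskip

For $K=\{1\}$ this is the Boone--Higman conjecture, and that case is not new. Zaremsky \cite{zaremsky24} proved that the simple groups $SV_G$ of \cite{belk22}, the twisted Brin--Thompson groups, are finitely presented exactly for actions of type~(A). He conjectured that every finitely generated group with solvable word problem embeds in a group with such an action. This was proved by OpenAI \cite{openai_bh} using finitely presented algebras and Steinberg groups, and the Boone--Higman conjecture followed. Companion papers \cite{openai_simple,openai_universal} obtain overgroups of type $\F_\infty$ in both the Boone--Higman and Higman settings. We do not address higher finiteness properties here (see Question~\ref{quest:Finfty}).

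For $K\ne\{1\}$ the closest earlier results are as follows. Wagner \cite{wagner} proved that Higman embeddings can be chosen with the congruence extension property, which says that $M\mapsto M\cap G$ is surjective onto the normal subgroups of $G$. The new point in Corollary~\ref{cor:higman} is injectivity. Fournier-Facio, Wu and Zaremsky \cite{ffwz} call a group \emph{relatively simple} if it has a largest proper normal subgroup, and construct a finitely presented relatively simple group from any action of type~[A] (their type~$[\mathrm{A}_2]$). Their input is already finitely presented, with finitely generated stabilizers. Theorem~\ref{thrm:main} starts from an arbitrary computable action, and it also tells us which actions extend to actions of type~[A] (Corollary~\ref{cor:actions}).

\medskip

The main step of the proof is to construct a finitely generated group $U$ that is a Houghton-like group with labels in $U$ itself. Each generator of $U$ may carry infinitely many labels, which allows finitely many relations to force all the relations of $U$ in a smaller copy of $U$. On the other hand, an element that induces the trivial permutation carries only finitely many labels, and this is what keeps the normal subgroups under control. The group $\Gamma$ is then a Thompson-like group built from $U$.

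We take one important idea from \cite{openai_bh}, namely bounded self-reference: an object is made to encode itself by a fixed point argument, with codes so long that each recursive call concerns a shorter word. The use of a self-embedding to obtain finite presentability is likewise inspired by \cite{openai_bh,openai_simple,openai_universal}. No results of those papers are used. Our only deep input is the undistorted form of Higman's theorem due to Birget, Ol'shanskii, Rips and Sapir (Citation~\ref{cit:bors}).

\medskip

Section~\ref{sec:houghton} introduces labeled Houghton groups. In Section~\ref{sec:prep} we reduce Theorem~\ref{thrm:main} to a convenient special case, and in Section~\ref{sec:self} we construct $U$. Section~\ref{sec:stein} defines $\Gamma$ and proves that it is finitely presented, and Section~\ref{sec:normal} determines its normal subgroups, which completes the proof. Consequences and open questions are collected in Section~\ref{sec:apps}.

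%-------------------------------------------------
\section{Labeled Houghton groups}\label{sec:houghton}

Groups act on the left, $\N=\{0,1,\dots\}$, and we write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. For a group $A$ and a set $\Omega$, an element $u$ of the unrestricted wreath product $A\Wr\Sym(\Omega)$ consists of a permutation of $\Omega$ and a \emph{label} $u|_\omega\in A$ for each $\omega\in\Omega$, with $(uv)|_\omega=u|_{v\omega}\,v|_\omega$. The elements that move finitely many points and have finitely many non-trivial labels form the subgroup $A\wr\Symfin(\Omega)$. Write $\iota_\omega(a)$ for the element with trivial permutation whose label is $a$ at $\omega$ and trivial elsewhere.

Let $B$ be a group with a fixed generating set, and $E$ a proper subgroup. Put $I=B/E$, let $i_0\in I$ be the trivial coset, and let $C$ be the \emph{core} of $E$, that is, the kernel of the action on $I$. Let $\chi\colon E\to A$ be a surjective homomorphism with $\chi(C)=\{1\}$. Choose coset representatives $q_i$ for $i\in I$ with $q_{i_0}=1$, and set $\kappa(b,i)\coloneqq\chi(q_{bi}^{-1}bq_i)$. Then
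\[
\kappa(bb',i)=\kappa(b,b'i)\,\kappa(b',i)\text{.}
\]
Also $\kappa(\varepsilon,i_0)=\chi(\varepsilon)$ for $\varepsilon\in E$, and $\kappa(b,i)=1$ for $b\in C$.

Let $\Omega\coloneqq(I\sqcup\{*\})\times\N$, viewed as a union of rays, and let $o\coloneqq(*,0)$. We work in the direct product $(A\Wr\Sym(\Omega))\times B$, and write $\beta$ for the projection to the second factor. Embed $B$ in this product as follows. An element $b\in B$ sends $(i,k)$ to $(bi,k)$ with label $\kappa(b,i)$ for $i\in I$, it fixes the ray $*$ pointwise with trivial labels, and $\beta(b)=b$. Let $s$ be the element with trivial labels and $\beta(s)=1$ that acts by
\[
\cdots\mapsto(*,1)\mapsto(*,0)\mapsto(i_0,0)\mapsto(i_0,1)\mapsto\cdots
\]
and fixes all other points.

\begin{definition}[Labeled Houghton group]
The \emph{labeled Houghton group} $H=H(B,E,\chi)$ is the group generated by this copy of $B$ and the element $s$.
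\end{definition}

The name refers to Houghton's groups of eventual translations of rays \cite{houghton78}. There is a homomorphism
\[
\pi\colon H\to\Z\wr_I B
\]
that is the identity on $B$ and sends $s$ to the generator of the copy of $\Z$ indexed by $i_0$. Indeed, a word of length $n$ moves the points $(i,k)\in I\times\N$ with $k\ge n$ just as it does in the natural action of $\Z\wr_I B$ on $I\times\Z$, and this together with $\beta$ determines its value in $\Z\wr_I B$.

Let $w$ be a word of length $n$ in $s$ and the generators of $B$. Let $J_w$ consist of $*$ and the points $b^{-1}i_0$, where $b$ is obtained from a suffix of $w$ by deleting the letters $s^{\pm1}$. Define the finite set
\[
\Omega_w\coloneqq J_w\times\{0,\dots,n-1\}\text{,}
\]
which is empty when $w$ is.

\begin{lemma}[Short labels]\label{lem:labels}
Let $w$ be a word of length $n$ with $\pi(w)\in C$.
\begin{enumerate}
\item Every point outside $\Omega_w$ is fixed by $w$ and has trivial label.
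\item If $w$ fixes $\omega\in\Omega_w$, then there is a word $w[\omega]$ of length at most $3n$ in the generators of $B$, representing an element of $E$, such that $w|_\omega$ is conjugate in $A$ to $\chi(w[\omega])$. If $\omega=o$ then $w|_o=\chi(w[o])$.
\end{enumerate}
The words $w[\omega]$ do not depend on $A$ or $\chi$. Given an algorithm for membership in $E$, we can compute them, along with $\Omega_w$ and the action of $w$ on it.
\end{lemma}

\begin{proof}
Follow a point as the letters of $w$ are applied from right to left. If it never visits the ray $*$, then it moves as it would under $\pi(w)\in C$. It is therefore fixed, with a label of the form $\kappa(\beta(w),i)=1$. If it always stays in the ray $*$, then its label is trivial, and it is fixed because $s$ has exponent sum zero in $w$. Any other point crosses between $o$ and $(i_0,0)$ at some step, and considering the first such step shows that it started in $\Omega_w$. This proves (i).

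For (ii), let $p$ be the word obtained from $w$ by keeping only those letters from $B$ that are applied while the point is outside the ray $*$. Let $i$ index the ray containing $\omega$, except that $i=i_0$ if that ray is $*$. The point enters and leaves the ray $*$ only through the ray $i_0$, so $pi=i$ and $w|_\omega=\kappa(p,i)$. The definition of $J_w$ provides a word $q$ of length at most $n$ with $i=qi_0$; we use the shortest suffix that works, so $q$ is empty if $i=i_0$. Put $w[\omega]\coloneqq q^{-1}pq$. This lies in $E$, and
\[
\chi(w[\omega])=\kappa(q^{-1}pq,i_0)=\kappa(q,i_0)^{-1}\,\kappa(p,i)\,\kappa(q,i_0)\text{.}
\]
To find $\Omega_w$, $p$ and $q$ we only need to decide when two cosets of $E$ are equal.
\end{proof}

In particular, a word $w$ is trivial in $H$ if and only if
\begin{equation}\label{eq:trivial}
\pi(w)=1\text{,}\quad\text{and}\quad w\omega=\omega\ \text{ and }\ \chi(w[\omega])=1\ \text{ for all }\omega\in\Omega_w\text{.}
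\end{equation}

Let $\rho\colon\Omega\to\Omega\setminus\{o\}$ be the bijection that sends $(*,k)$ to $(*,k+1)$ and fixes the other rays. For $u\in H$, let $\rho_*u$ be the element obtained by transporting the permutation and labels of $u$ along $\rho$, fixing $o$ with trivial label, and keeping $\beta(u)$. Part~(iv) of the next lemma is a labeled analog of the strong shift-similarity of \cite{mallery}.

\begin{lemma}[Structure]\label{lem:structure}
The following hold.
\begin{enumerate}
\item $[\varepsilon,s]=\iota_o(\chi(\varepsilon))$ for all $\varepsilon\in E$, and $\iota_o(A)$ commutes with $B$.
\item $\ker\pi=A\wr\Symfin(\Omega)$.
\item The kernel of the action of $H$ on $\Omega$ is $\big(\bigoplus_\Omega A\big)\times C$, and $\pi$ maps it into $C$.
\item $\Stab_H(o)=\iota_o(A)\times\rho_*H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The element $\varepsilon$ fixes the rays $*$ and $i_0$ pointwise, with labels $1$ and $\chi(\varepsilon)$ respectively. Conjugating it by $s$ only changes the label at $o$, from $1$ to $\chi(\varepsilon)$. The second claim holds because $B$ fixes $o$ with trivial label.

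(ii) One inclusion is Lemma~\ref{lem:labels}(i). For the other, $\ker\pi$ contains $\iota_o(A)$ by (i). If $b\in B\setminus E$, then $[s,bsb^{-1}]$ lies in $\ker\pi$ and acts on $\Omega$ by transposing $(*,0)$ and $(*,1)$. Conjugating by powers of $s$ and then by $B$ gives transpositions along the edges of a connected graph on $\Omega$. Hence $\ker\pi$ maps onto $\Symfin(\Omega)$, and the claim follows.

(iii) If $u$ acts trivially on $\Omega$ then $\pi(u)\in C$. Elements of $C$ have trivial permutation and trivial labels, so this follows from (ii).

(iv) We have $\rho_*b=b$ for $b\in B$, and $\rho_*s\in s\Symfin(\Omega)$. Hence $\rho_*H\le H$ and $\pi\circ\rho_*=\pi$. If $u$ fixes $o$, then $u(\rho_*u)^{-1}$ is an element of $\ker\pi$ that fixes $o$, so by (ii) it lies in $\iota_o(A)\times\rho_*(\ker\pi)$.
\end{proof}

As a first application we embed countable groups in finitely generated ones. Let $A$ be generated by $a_1,a_2,\dots$. Take $B$ to be free on $\alpha_1,\alpha_2,\alpha_3$, and let $E$ be generated by the elements $\varepsilon_m=\alpha_1^m\alpha_2^m\alpha_1^{-m}$ for $m\ge1$. No letters $\alpha_2^{\pm1}$ cancel in a reduced product $\varepsilon_{m_1}^{\pm1}\cdots\varepsilon_{m_k}^{\pm1}$, so such a product has length at least $m_1+\cdots+m_k$ in $B$. Thus the $\varepsilon_m$ form a free basis of $E$, and membership in $E$ is decidable. The core of $E$ is trivial, since $E$ lies in a proper free factor. Set $\chi(\varepsilon_m)=a_m$, write $\widehat A\coloneqq H(B,E,\chi)$, and identify $A$ with $\iota_o(A)$.

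\begin{lemma}\label{lem:envelope}
The group $\widehat A$ is finitely generated. If $A$ is recursively presented, or has solvable word problem, then the same is true of $\widehat A$. An element of $A$ with word length $\ell$ in $\widehat A$ can be written as $a_{m_1}^{\pm1}\cdots a_{m_k}^{\pm1}$ with $m_1+\cdots+m_k\le3\ell$.
\end{lemma}

\begin{proof}
The generators are $\alpha_1,\alpha_2,\alpha_3,s$. The second claim follows from \eqref{eq:trivial}, and the third from Lemma~\ref{lem:labels}(ii) with $\omega=o$.
\end{proof}

%-------------------------------------------------
\section{Preparing the action}\label{sec:prep}

For a normal subgroup $K$ of a group $G$, write $\Norm(G,K)$ for the set of normal subgroups of $G$ contained in $K$.

\begin{definition}[Tight, perfect]
Suppose that $G\le G'$, and that $K'$ is normal in $G'$ with $K'\cap G=K$. Call the inclusion $(G,K)\le(G',K')$ \emph{tight} if intersection with $G$ is a bijection $\Norm(G',K')\to\Norm(G,K)$. Call the pair $(G,K)$ \emph{perfect} if $[N,G]=N$ for all $N\in\Norm(G,K)$.
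\end{definition}

A composition of tight inclusions is tight. Perfect pairs are useful because they behave well under direct sums.

\begin{lemma}\label{lem:sums}
Let $(G,K)$ be perfect, and let $\Lambda$ be a group with a normal subgroup $Z=\bigoplus_{v\in S}K$. Assume the following.
\begin{enumerate}
\item $\Lambda$ permutes the summands transitively, and each resulting map between two summands is given by conjugation by an element of $G$.
\item For all $z\in Z$, $v\in S$ and $g\in G$, the element obtained from $z$ by replacing the coordinate $z_v$ with $z_v^g$ is conjugate to $z$ in $\Lambda$.
\end{enumerate}
Then $\Norm(\Lambda,Z)=\{\bigoplus_S N\mid N\in\Norm(G,K)\}$, and $(\Lambda,Z)$ is perfect.
\end{lemma}

\begin{proof}
Each $\bigoplus_S N$ is normal by (i). Let $M\in\Norm(\Lambda,Z)$. Its intersection $N$ with a summand is normal in $G$ by (ii), and does not depend on the summand by (i). Let $z\in M$ and $v\in S$, and let $N'$ be the normal closure of $z_v$ in $G$. By (ii) we have $[z_v,g]\in N$ for all $g\in G$, so $N'=[N',G]\le N$. Hence $M=\bigoplus_S N$. Finally, (ii) shows that $[M,\Lambda]$ contains $\bigoplus_S[N,G]=M$.
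\end{proof}

\begin{proposition}\label{prop:prep}
Let $G$ be recursively presented and act computably on $Y$ with kernel $K$. Then this action extends to a transitive computable action of a finitely generated, recursively presented group $G'\ge G$ on a set $Y'\supseteq Y$, with kernel $K'$, such that $(G',K')$ is perfect and $(G,K)\le(G',K')$ is tight.
\end{proposition}

\begin{proof}
We arrange transitivity, perfectness and finite generation in turn.

First let $G$ act on $Y_1=Y\times\N$ through the first coordinate, and put $G_1=\Symfin(Y_1)\rtimes G$. This is recursively presented, and acts computably and transitively on $Y_1$. An element of $G\setminus K$ moves infinitely many points, so the kernel is still $K$. Since $K$ commutes with $\Symfin(Y_1)$, the inclusion $(G,K)\le(G_1,K)$ is tight. Identify $Y$ with $Y\times\{0\}$.

The second step is a variant of Thompson's labeled groups \cite{thompson80}. By an \emph{interval} we mean a set $[a,b)\cap\Q$ with $a<b$ rational. Let $\Pi$ be the group of bijections of $\Q$ that are increasing and affine on each of finitely many disjoint intervals, and the identity elsewhere. For $N\le G_1$ let $\mathcal S(N)$ be the group of functions $\Q\to N$ that are constant on each of finitely many disjoint intervals, and trivial elsewhere. Put $G_2=\mathcal S(G_1)\rtimes\Pi$. As generators take all elements of $\Pi$, and all generators of $G_1$ placed on single intervals. The trivial words are then recursively enumerable. The natural action of $G_2$ on $Y_2=\Q\times Y_1$ is computable and transitive, with kernel $K_2=\mathcal S(K)$. Embed $G_1$ in $G_2$ by placing it on $[0,1)$, and identify $Y_1$ with $\{0\}\times Y_1$.

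Let $M\in\Norm(G_2,K_2)$. Since $\Pi$ is transitive on intervals, the set $N$ of $g\in K$ that lie in $M$ when placed on an interval does not depend on the interval, and $N$ is normal in $G_1$. Suppose $f\in M$ takes the value $g$ on an interval $J$. Choose intervals $J'$ and $J''$, disjoint from each other and from $J$, on which $f$ is trivial. Choose $h\in\Pi$ supported on $J\cup J'\cup J''$ that maps $J$ onto $J\cup J'$ and maps $J'\cup J''$ onto $J''$. Then $f^{-1}hfh^{-1}$ is $g$ placed on $J'$. This shows both that $M=\mathcal S(N)$ and that $[M,G_2]=M$. Conversely $\mathcal S(N)$ is normal for each $N\in\Norm(G_1,K)$. Thus $(G_2,K_2)$ is perfect and $(G_1,K)\le(G_2,K_2)$ is tight.

Finally let $G'=\widehat{G_2}$, defined using a computable choice of coset representatives. It acts on $Y'=\Omega\times Y_2$ by $u(\omega,y)=(u\omega,u|_\omega\,y)$, and we identify $Y_2$ with $\{o\}\times Y_2$. This action is computable. By Lemma~\ref{lem:structure} it is transitive, with kernel $K'=\bigoplus_\Omega K_2$. Now apply Lemmas~\ref{lem:envelope} and~\ref{lem:sums}, using the elements $\iota_\omega(g)$ for hypothesis~(ii) of the latter.
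\end{proof}

%-------------------------------------------------
\section{A group with labels in itself}\label{sec:self}

In this section we find a labeled Houghton group that is isomorphic to its own group of labels. We need two known results. Write $W_{n,0},W_{n,1},\dots$ for the standard list of recursively enumerable sets of group words in $n$ letters.

\begin{cit}[Kleene's recursion theorem, see {\cite[Chapter~11]{rogers67}}]\label{cit:kleene}
Fix $n$. If $R_e$ is a set of group words in $n$ letters that is recursively enumerable uniformly in $e$, then $R_e=W_{n,e}$ for some $e$.
\end{cit}

\begin{cit}\cite{bors02}\label{cit:bors}
Every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with solvable word problem.
\end{cit}

More precisely, the main theorem of \cite{bors02} takes a time bound $T$ for the word problem with $T^4$ superadditive, and gives an undistorted embedding in a finitely presented group with isoperimetric function $n^2T(n^2)^4$. Taking $T$ computable gives the statement above. It also follows from \cite[Theorem~A]{wagner}.

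For $n\ge1$ and $e\ge0$, let $r_1,r_2,\dots$ be a list, computable uniformly in $(n,e)$ and with repetitions allowed, of the words in $W_{n,e}$ together with the empty word. Put $z_j=c^jdc^{-j}$, and define
\[
E_{n,e}\coloneqq\big\langle x_1,\dots,x_n,c,d,t\ \big|\ z_j^t=r_j(x_1,\dots,x_n)\,z_j\ \text{ for all }j\ge1\big\rangle\text{.}
\]
In the free group on $x_1,\dots,x_n,c,d$, the retraction killing the $x_i$ sends $r_jz_j$ to $z_j$. Hence the $z_j$ and the $r_jz_j$ are free bases of two subgroups with decidable membership, and the isomorphism between these subgroups is computable in both directions. So $E_{n,e}$ is an HNN extension, and by Britton's lemma its word problem is solvable, uniformly in $(n,e)$.

\begin{lemma}\label{lem:D}
There exist a finitely presented group $D$ with solvable word problem and a constant $L$ with the following property. Each $E_{n,e}$ is a subgroup of $D$ with trivial core, words for its generators can be computed from $(n,e)$, and word lengths satisfy
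\[
|\varepsilon|_{E_{n,e}}\le\frac Ln\,|\varepsilon|_D\qquad\text{for all }\varepsilon\in E_{n,e}\text{.}
\]
In particular, uniformly in $(n,e)$, we can decide whether a word in the generators of $D$ represents an element of $E_{n,e}$, and if so find a shortest word for it in the generators of $E_{n,e}$.
\end{lemma}

\begin{proof}
Let $A=\bigoplus_{n,e}E_{n,e}$. List the generators of all the summands computably as $a_1,a_2,\dots$, inserting trivial elements if necessary, so that the generators of $E_{n,e}$ have indices at least $n$. Then $A$ has solvable word problem, and hence so does $\widehat A$. Projecting the expression in Lemma~\ref{lem:envelope} to the summand $E_{n,e}$ gives $|\varepsilon|_{E_{n,e}}\le\frac3n|\varepsilon|_{\widehat A}$. Embed $\widehat A$ in a group $D_0$ as in Citation~\ref{cit:bors}, and put $D=D_0*\Z$. The free factor $D_0$ is undistorted and has trivial core. The last sentence of the lemma follows by a finite search.
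\end{proof}

From now until the end of Section~\ref{sec:normal}, let $G$ be a finitely generated, recursively presented group acting computably and transitively on $Y$, with kernel $K$, and assume that $(G,K)$ is perfect. Fix $y\in Y$ and put
\[
B\coloneqq D\times G\text{.}
\]
Fix an integer $n>3L$ and an alphabet $\sigma_1,\dots,\sigma_n$, in which $\sigma_1,\dots,\sigma_{n-1}$ stand for the generators of $D$ and $G$, and $\sigma_n$ stands for $s$. We can make $n$ this large by repeating generators. For each $e$, define
\[
U_e\coloneqq\langle\sigma_1,\dots,\sigma_n\mid W_{n,e}\rangle\qquad\text{and}\qquad E_e\coloneqq E_{n,e}\times\Stab_G(y)\le B\text{.}
\]
Membership in $E_e$ is decidable, uniformly in $e$, and the core of $E_e$ is $K$. Let $\chi_e\colon E_e\to U_e$ be the surjection that sends $x_i$ to $\sigma_i$ and kills $c$, $d$, $t$ and $\Stab_G(y)$. We get a labeled Houghton group $H_e\coloneqq H(B,E_e,\chi_e)$ with labels in $U_e$. A word in the $\sigma_i$ can now be evaluated either in $U_e$ or in $H_e$.

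Suppose that $w$ is such a word, that $\pi(w)\in K$, and that $w$ fixes $\omega\in\Omega_w$, all in $H_e$. Take the lexicographically first shortest word in the generators of $E_{n,e}$ for the $D$-component of $w[\omega]$, and apply $\chi_e$ to it letter by letter. Call the resulting word $w_\omega$. By Lemmas~\ref{lem:labels} and~\ref{lem:D},
\begin{equation}\label{eq:contract}
w|_\omega\text{ is conjugate to }w_\omega\text{ in }U_e\text{,}\qquad\text{and}\qquad|w_\omega|\le\frac{3L}n\,|w|<|w|\text{.}
\end{equation}

Let $R_e$ be the smallest set of words that contains $w$ whenever $\pi(w)=1$, $w$ fixes $\Omega_w$ pointwise, and $w_\omega\in R_e$ for all $\omega\in\Omega_w$. The condition $\pi(w)=1$ is recursively enumerable, since $B$ is recursively presented and membership in $E_e$ is decidable. The other data are computable from $w$ and $e$. Hence $R_e$ is recursively enumerable, uniformly in $e$. By Citation~\ref{cit:kleene} we can fix $e$ with
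\[
R_e=W_{n,e}\text{.}
\]
We drop this $e$ from the notation, and write $R$, $U$, $E$, $\chi$ and $H$.

If $w\in R$, then every $w_\omega$ lies in $R$ and so is trivial in $U$. By \eqref{eq:trivial}, $w$ is trivial in $H$. The identity map on words therefore induces a surjective homomorphism
\[
\Theta\colon U\to H\le(U\Wr\Sym(\Omega))\times B\text{.}
\]
Through $\Theta$, each $u\in U$ has a permutation of $\Omega$, labels $u|_\omega\in U$, and a value $\beta(u)\in B$.

Let $T=\Omega^*$ be the rooted tree of finite words in $\Omega$, with root $\varnothing$, and let $X=T\times B$. For $x=(v,b)\in X$ and $\omega\in\Omega$ write $\omega x=(\omega v,b)$. By induction on the length of $v$, the rules
\[
u(\varnothing,b)=(\varnothing,\beta(u)b)\qquad\text{and}\qquad u(\omega x)=(u\omega)(u|_\omega\,x)
\]
define an action of $U$ on $X$. Call an injection $f\colon X\to X$ a \emph{$B$-map} if it commutes with right multiplication by $B$. Such a map has the form $f(v,b)=(f(v),f_v\,b)$ for an injection of $T$ and elements $f_v\in B$, and we call $f_v$ the \emph{twist} of $f$ at $v$. The group $U$ acts by $B$-maps. Let
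\[
Z\coloneqq\bigoplus_T K
\]
be the group of $B$-maps that fix $T$ pointwise and have finitely many non-trivial twists, all in $K$. Since $K$ is normal in $B$, every bijective $B$-map normalizes $Z$.

\begin{proposition}\label{prop:self}
The action of $U$ on $X$ is faithful, and $\Theta$ is an isomorphism. Any element of $U$ that fixes $T$ pointwise lies in $Z$.
\end{proposition}

\begin{proof}
Let $w$ be a word that fixes $T$ pointwise. We show by induction on $|w|$ that $w$ acts as an element of $Z$, and that $w\in R$ if $w$ acts trivially on $X$. Both claims are clear for the empty word.

Since $w$ fixes $\Omega$ we have $\pi(w)=\beta(w)\in K$. The labels of $w$ outside the finite set $\Omega_w$ are trivial. The other labels fix $T$, and by \eqref{eq:contract} they are conjugate in $U$ to the shorter words $w_\omega$. By induction they act as elements of $Z$, and hence so does $w$. If $w$ acts trivially on $X$, then $\pi(w)=1$ and each $w_\omega$ acts trivially on $X$. By induction each $w_\omega$ lies in $R$, and so $w\in R$.

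Thus the action is faithful. It factors through $\Theta$, so $\Theta$ is injective.
\end{proof}

We now identify $U$ with $H$. In particular $U$ contains $B$, hence $G$, and $\iota_o$ is an embedding of $U$ into itself. We make no claim that $U$ is finitely presented. The following substitute is proved by a version of Higman's rope trick \cite{higman61}.

\begin{proposition}\label{prop:factor}
The embedding $\iota_o\colon U\to U$ factors through a finitely presented group.
\end{proposition}

\begin{proof}
Let $P$ be the quotient of $D*\langle s\rangle$ by the following finitely many relations: $s$ commutes with $c$, $d$ and $t$, and each $\xi_i\coloneqq[x_i,s]$ commutes with each generator of $D$. These relations hold in $U$ by Lemma~\ref{lem:structure}(i), so we have a homomorphism $P\to U$ with $\xi_i\mapsto\iota_o(\sigma_i)$.

In $P$ we have $x_i^s=x_i\xi_i$, and the $\xi_i$ commute with $D$. Conjugating the relation $z_j^t=r_j(x_1,\dots,x_n)z_j$ by $s$ therefore gives
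\[
z_j^t=r_j(x_1,\dots,x_n)\,r_j(\xi_1,\dots,\xi_n)\,z_j\text{.}
\]
Hence $r_j(\xi_1,\dots,\xi_n)=1$ for all $j$, and $\sigma_i\mapsto\xi_i$ defines a homomorphism $U\to P$. The composition $U\to P\to U$ is $\iota_o$.
\end{proof}

%-------------------------------------------------
\section{A Thompson-like group and its Stein complex}\label{sec:stein}

We now enlarge $U$ to a group $\Gamma$, in the spirit of the R\"over--Nekrashevych groups \cite{nekrashevych04}, and study it using a complex of the kind introduced by Stein \cite{stein92} and Farley \cite{farley03}. Our tree is not locally finite, so we split off one branch at a time.

For $v\in T$ let $\lambda_v\colon X\to X$ be the $B$-map that adds the prefix $v$, and write $\lambda=\lambda_o$. Extend $\rho$ to a $B$-map of $X$ with trivial twists, by fixing the root and applying $\rho$ to the first letter of every other vertex. Then $X=\lambda X\sqcup\rho X$. For a $B$-map $f$ and a bijective $B$-map $\gamma$, let $f_*\gamma$ act as $f\gamma f^{-1}$ on $fX$ and trivially elsewhere. This agrees with the earlier notation $\rho_*u$, and $\lambda_*u=\iota_o(u)$ for $u\in U$.

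Let $F_k=\{(*,0),\dots,(*,k-1)\}$. For $F\subseteq\Omega$ of size $k$, choose $\tau\in\Symfin(\Omega)\le U$ with $\tau F_k=F$, and put $\rho_F\coloneqq\tau\rho^k$. The image of $\rho_F$ is the complement of the sets $\lambda_\omega X$ for $\omega\in F$. If $u\in U$ fixes $F_k$ pointwise, then applying Lemma~\ref{lem:structure}(iv) $k$ times gives $u\rho^k\in\rho^kU$. The same holds if $u$ only preserves $F_k$, since permutations of $F_k$ act trivially on $\rho^kX$. It follows that $\rho_FU$ does not depend on $\tau$, and that for all $u\in U$,
\begin{equation}\label{eq:charts}
\begin{aligned}
u\lambda_\omega U&=\lambda_{u\omega}U\text{,}&\qquad u\rho_FU&=\rho_{uF}U\text{,}\\
\rho_F\lambda_\omega&=\lambda_{\rho_F(\omega)}\text{,}&\rho_F\rho_{F'}U&=\rho_{F\cup\rho_F(F')}U\text{.}
\end{aligned}
\end{equation}

\begin{definition}[Chart, frame, splitting]
A \emph{chart} is a set $fU$, where $f$ is a $B$-map. Its \emph{image} is $fX$ and its \emph{root} is $f(\varnothing)\in T$. A \emph{frame} is a finite set of charts whose images partition $X$, and its \emph{rank} is the number of charts. A \emph{splitting} of a frame replaces one chart $fU$ by the two charts $f\lambda_\omega U$ and $f\rho_{\{\omega\}}U$, for some $\omega\in\Omega$. Write $\fa\le\fb$ if $\fb$ is obtained from $\fa$ by a sequence of splittings.
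\end{definition}

By the first line of \eqref{eq:charts}, the possible splittings of $fU$ do not depend on the representative $f$. By the second line and induction, the frames above $\fa=\{f_1U,\dots,f_mU\}$ are described by tuples $(T_1,\dots,T_m)$ of finite subtrees of $T$ containing the root. The frame corresponding to such a tuple consists of the charts
\begin{equation}\label{eq:forest}
f_j\lambda_v\rho_FU\text{,}\qquad\text{where }v\in T_j\text{ and }F=\{\omega\mid v\omega\in T_j\}\text{,}
\end{equation}
and a splitting adds one vertex to one of the $T_j$. The chart \eqref{eq:forest} has root $f_j(v)$, so a frame above $\fa$ is determined by its set of roots. Taking unions of subtrees, we see that any two frames above $\fa$ have a common upper bound.

Having a common upper bound is therefore an equivalence relation on frames. Let $\cP$ be the class of the frame $\{U\}$, which is a directed poset. The bijective $B$-maps act on frames by composition on the left, and preserve the order.

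\begin{definition}[The group $\Gamma$]
Let $\Gamma$ be the group of bijective $B$-maps that preserve $\cP$.
\end{definition}

A bijective $B$-map lies in $\Gamma$ as soon as it sends one frame of $\cP$ into $\cP$. So if $\{f_1U,\dots,f_mU\}$ and $\{f_1'U,\dots,f_m'U\}$ lie in $\cP$, then the map $\gamma$ defined by $\gamma f_j=f_j'$ lies in $\Gamma$. Thus $\Gamma$ is transitive on the frames of $\cP$ of each rank $m$, and the stabilizer of such a frame is $U\wr\Sigma_m$, with base group $\prod_j(f_j)_*U$. In particular $G\le U\le\Gamma$.

\begin{lemma}[Merging]\label{lem:merge}
Let $f_0U,\dots,f_kU$ be distinct charts of a frame. There is a unique chart $fU$ such that, for some $F\subseteq\Omega$, we have $f\rho_FU=f_0U$ and $\{f\lambda_\omega U\mid\omega\in F\}=\{f_1U,\dots,f_kU\}$.
\end{lemma}

\begin{proof}
Define $f$ by $f\rho^k=f_0$ and $f\lambda_{(*,j-1)}=f_j$ for $1\le j\le k$. Let $f'$ be another solution. After composing $f'$ with an element of $\Symfin(\Omega)$, we may assume that $f'\rho^kU=f_0U$ and $f'\lambda_{(*,j-1)}U=f_jU$. Then $f^{-1}f'$ lies in $(\rho^k)_*U\times\prod_{\omega\in F_k}\iota_\omega(U)\le U$.
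\end{proof}

In particular, let $fU$ belong to a frame of $\cP$ of rank at least $2$. Merging the other charts, and comparing with $\{\lambda U,\rho U\}$, we get
\begin{equation}\label{eq:conj}
f=\gamma\lambda\quad\text{for some }\gamma\in\Gamma\text{.}
\end{equation}

\begin{definition}[Stein complex]
The \emph{Stein complex} $\cX$ has a vertex for each frame in $\cP$ of rank at least $3$. It has a $k$-cube for each vertex $\fa$ and each set of $k$ distinct splittings of $\fa$, the vertices of this cube being obtained by performing the subsets of these splittings. Let $\cX_m$ be the subcomplex of cubes all of whose vertices have rank at most $m$.
\end{definition}

Rank extends affinely over each cube to a Morse function in the sense of \cite{bestvina97}. We will use the Morse lemma \cite[Lemma~2.5 and Corollary~2.6]{bestvina97}: up to homotopy, $\cX_m$ is obtained from $\cX_{m-1}$ by coning off the descending links of the vertices of rank $m$.

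\begin{lemma}\label{lem:sc}
The complex $\cX$ is simply connected, and so is $\cX_9$. Every descending link is finite.
\end{lemma}

\begin{proof}
Since $\cP$ is directed, $\cX$ is connected. An ascending edge path from $\fa$ to $\fb$ amounts to an order in which to add the vertices of a finite forest, with parents added before their children. Any two such orders differ by a sequence of exchanges of consecutive unrelated vertices, and each exchange is a homotopy across a square. So ascending paths with the same endpoints are homotopic. Given an edge loop, join each of its vertices to a common upper bound by an ascending path. This shows that the loop is null-homotopic.

Now let $\fb$ have rank $m$. Lemma~\ref{lem:merge} describes the cubes with top vertex $\fb$, and hence the descending link. Its vertices are the ordered pairs of distinct charts of $\fb$, which we call (child, parent). A set of at most $m-3$ pairs spans a simplex if and only if no chart occurs twice as a child, or as both a child and a parent. This complex is finite.

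Suppose $m\ge10$. Given any four vertices of the descending link, some pair uses none of their charts, and this pair cones off the subcomplex that they span. Hence the link is connected, every edge loop of length at most four is null-homotopic, and every path of three edges is homotopic rel endpoints to a path of two edges. The link is therefore simply connected, and the Morse lemma shows that $\cX_9$ is simply connected.
\end{proof}

\begin{proposition}\label{prop:fp}
The group $\Gamma$ is finitely presented.
\end{proposition}

\begin{proof}
The action on $\cX_9$ preserves the orientation of edges. It is cocompact, since there is one orbit of vertices of each rank and descending links are finite. The vertex stabilizers $U\wr\Sigma_m$ are finitely generated. So are the edge stabilizers, since each has finite index in the stabilizer of its upper endpoint. By Brown's presentation theorem \cite[Theorem~1]{brown84}, $\Gamma$ is obtained from the free product of finitely many vertex stabilizers by adding finitely many generators and relations. Since $U$ is finitely generated, each $U\wr\Sigma_m$ is in turn obtained in this way from the free product of $m$ copies of $U$.

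We conclude that $\Gamma$ has a presentation on finitely many generators whose relators are a finite set together with finitely many families
\[
\{r(f_*\sigma_1,\dots,f_*\sigma_n)\mid r\in R\}\text{,}
\]
where $fU$ is a chart in a frame of rank at least $3$. By \eqref{eq:conj}, the embedding $f_*\colon U\to\Gamma$ is conjugate to $\lambda_*=\iota_o$. By Proposition~\ref{prop:factor} it factors as $U\to P\to\Gamma$, with $P$ finitely presented.

For each family, add to the presentation a copy of the generators and relators of $P$. Also add relations equating these generators with words for their images in $\Gamma$, and relations equating each $f_*\sigma_i$ with the image of $\sigma_i$ in this copy of $P$. These finitely many additions do not change the group. They imply the whole family, because $U\to P$ is a homomorphism. We can therefore delete all the families.
\end{proof}

\begin{proposition}\label{prop:typeA}
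The action of $\Gamma$ on $T$ is highly transitive, with finitely generated point stabilizers. It extends the action of $G$ on $Y$.
\end{proposition}

\begin{proof}
By \eqref{eq:forest}, any finite subset of $T$ is among the roots of a frame above $\{U\}$, of any sufficiently large rank. Since $\Gamma$ can match up the charts of two frames of equal rank in any order, it is highly transitive.

Fix $v\in T$, and let $\cX^v$ be the subcomplex spanned by the frames having $v$ as a root. This set of frames is non-empty and closed upwards, so $\cX^v$ is connected. Its descending links are obtained from those of $\cX$ by deleting the pairs whose child has root $v$. In rank at least $10$, any two remaining pairs still have a common neighbor, so these links are connected. Hence $\cX^v\cap\cX_9$ is connected. The group $\Stab_\Gamma(v)$ acts on it with one orbit of vertices in each rank, hence cocompactly. The vertex stabilizers have finite index in the groups $U\wr\Sigma_m$, so $\Stab_\Gamma(v)$ is finitely generated.

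Finally, $I=D/E_{n,e}\times Y$ contains the $G$-set $Y$, and hence so does $I\times\{0\}\subseteq\Omega\subseteq T$.
\end{proof}

%-------------------------------------------------
\section{Normal subgroups}\label{sec:normal}

It remains to list the normal subgroups of $\Gamma$. Note that an element $g\in G\le U$ fixes the root of $T$ and has twist $g$ there. If $g\in K$, then it fixes $T$ and has no other non-trivial twist. If $g\notin K$, then it moves a point of $\Omega$.

\begin{lemma}[Kernel]\label{lem:kernel}
The kernel of the action of $\Gamma$ on $T$ is $Z$, and $(G,K)\le(\Gamma,Z)$ is tight.
\end{lemma}

\begin{proof}
The group $\Gamma$ contains the summand of $Z$ at the root and is transitive on $T$, so it contains $Z$. Suppose $\gamma\in\Gamma$ fixes $T$ pointwise. Let $\fa=\{f_1U,\dots,f_mU\}$ be a common upper bound of $\{U\}$ and $\{\gamma^{-1}U\}$. Then $\fa$ and $\gamma\fa$ lie above $\{U\}$ and have the same roots, so they are equal, and $\gamma$ fixes each chart. Hence $\gamma=\prod_j(f_j)_*u_j$ for elements $u_j\in U$ that fix $T$. Proposition~\ref{prop:self} gives $u_j\in Z$, so $\gamma\in Z$.

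We now check the hypotheses of Lemma~\ref{lem:sums}. The first holds because twists lie in $B=D\times G$, and $D$ centralizes $K$. For the second, let $z\in Z$, $v\in T$ and $g\in G$. Choose a frame above $\{U\}$ whose roots include $v$ and the support of $z$. Let $f=\lambda_v\rho_F$ represent its chart with root $v$. Then $f_*g$ fixes $v$ with twist $g$, and fixes every other point in the support of $z$ with trivial twist. Conjugating $z$ by $f_*g$ therefore has the required effect.

So the normal subgroups of $\Gamma$ contained in $Z$ are the groups $\bigoplus_T N$ for $N\in\Norm(G,K)$, and $G\cap\bigoplus_T N=N$.
\end{proof}

\begin{lemma}[Relative simplicity]\label{lem:simple}
Every proper normal subgroup of $\Gamma$ is contained in $Z$.
\end{lemma}

\begin{proof}
We use Higman's double commutator argument \cite{higman54}. Let $M$ be a normal subgroup not contained in $Z$, and choose $\gamma\in M$ and $v\in T$ with $\gamma v\ne v$. Let $\fa\in\cP$ have both $v$ and $\gamma v$ as roots, and let $\fb$ be a common upper bound of $\fa$ and $\gamma^{-1}\fa$. If $fU$ is the chart of $\fb$ with root $v$, then $fX$ and $\gamma fX$ lie in the images of the charts of $\fa$ with roots $v$ and $\gamma v$ respectively. They are therefore disjoint. By \eqref{eq:conj}, after conjugating $\gamma$ we may assume that $\lambda X$ and $\gamma\lambda X$ are disjoint.

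Observe that $\lambda_*\Gamma\le\Gamma$. Indeed, for $\delta\in\Gamma$ the map $\lambda_*\delta$ sends $\{\lambda U,\rho U\}$ to $\{\lambda\delta U,\rho U\}$, and these frames have a common upper bound because $\{U\}$ and $\{\delta U\}$ do. For $a,b\in\lambda_*\Gamma$, the element $a^\gamma$ is supported outside $\lambda X$, so $[a^{-1},b]=[[a,\gamma],b]\in M$. Thus $\lambda_*[\Gamma,\Gamma]\le M$.

Given $B$-maps $f_1$ and $f_2$ with disjoint images, their \emph{swap} is the involution that exchanges $f_1x$ and $f_2x$ for all $x\in X$ and fixes everything else. The group $[\Gamma,\Gamma]$ contains $\lambda_*U$ by Lemma~\ref{lem:structure}(i). It also contains the swap of $\lambda$ and $\rho$, since this is an even element of the copy of $\Sigma_4$ in $\Gamma$ that permutes $\lambda\lambda$, $\lambda\rho$, $\rho\lambda$ and $\rho\rho$. Hence $M$ contains $(\lambda\lambda)_*U$, and the swap of $\lambda\lambda$ and $\lambda\rho$.

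Let $\{f_1U,\dots,f_mU\}$ be a vertex of $\cX$, so $m\ge3$, and let $i\ne j$. Merging all charts other than $f_iU$ and $f_jU$, and comparing with $\{\lambda\lambda U,\lambda\rho U,\rho U\}$, we find $\delta\in\Gamma$ with $\delta\lambda\lambda=f_i$ and $\delta\lambda\rho=f_j$. So $M$ contains $(f_i)_*U$ and the swap of $f_i$ and $f_j$. It follows that $M$ contains every vertex stabilizer.

Finally, the stabilizer of a vertex is transitive on ordered pairs of its charts, so there is just one orbit of edges between consecutive ranks. The quotient of the connected graph $\cX^{(1)}$ by $\Gamma$ is therefore a ray. Since this is a tree, $\Gamma$ is generated by vertex stabilizers, and $M=\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:main}]
By Proposition~\ref{prop:prep}, and since tight inclusions compose, we may assume that $G$ is finitely generated, the action is transitive, and $(G,K)$ is perfect. The group $\Gamma$ constructed above contains $G$, and is finitely presented by Proposition~\ref{prop:fp}. By Lemmas~\ref{lem:kernel} and~\ref{lem:simple}, the kernel $Z$ of its action on $T$ is its largest proper normal subgroup, and intersection with $G$ is a bijection from $\Norm(\Gamma,Z)$ to $\Norm(G,K)$. The remaining claims are Proposition~\ref{prop:typeA}.
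\end{proof}

%-------------------------------------------------
\section{Applications and questions}\label{sec:apps}

\subsection{Word problems and computable actions}

We begin with two converses to Theorem~\ref{thrm:main}. The first uses Kuznetsov's classical argument for simple groups.

\begin{proof}[Proof of Corollary~\ref{cor:bh}]
If (i) holds, then the action of $G$ on $G/K$ is computable and has kernel $K$, so Theorem~\ref{thrm:main} applies. Conversely, let $\Gamma$ be as in (ii). Then $G$ is recursively presented, being a finitely generated subgroup of a finitely presented group. An element $g\in G$ lies outside $K$ if and only if it lies in no proper normal subgroup of $\Gamma$. This happens if and only if adding the relation $g=1$ kills all the generators of $\Gamma$, which is a recursively enumerable condition. Membership in $K$ is recursively enumerable by assumption, so it is decidable.
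\end{proof}

The second is a version of Higman's theorem for actions.

\begin{corollary}\label{cor:actions}
Let a finitely generated group $G$ act on a non-empty set $Y$ with finitely many orbits. This extends to an action of type~[A] of some $\Gamma\ge G$ on some $S\supseteq Y$ if and only if $G$ is recursively presented and the action is computable for some numbering of $Y$. If these conditions hold and the action is faithful, then the extension can be taken of type~(A), with $\Gamma$ simple.
\end{corollary}

\begin{proof}
Given Theorem~\ref{thrm:main}, we only need to show that an action with such an extension is computable. Name each point of $S$ by a word in the generators of $\Gamma$ applied to one of finitely many orbit representatives. Equality of named points is recursively enumerable, since stabilizers are finitely generated subgroups of a finitely presented group. So is inequality, since two points are distinct if and only if some word sends them to one of finitely many fixed pairs of distinct points. Hence equality is decidable. Listing without repetition the images of finitely many $G$-orbit representatives under words in the generators of $G$ gives the required numbering of $Y$.
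\end{proof}

\subsection{The extra normal subgroup}

Corollary~\ref{cor:higman} cannot be improved to a bijection between all normal subgroups of $\Gamma$ and all normal subgroups of $G$. Kov\'acs, Neumann and Newman \cite{knn98} observed that $(\Z/p\Z)^2$ has no proper overgroup with this property. The same phenomenon occurs for groups that are not finitely presented.

\begin{proposition}\label{prop:sharp}
The group $G=\Z^2\wr\Z^2$ is finitely generated and has solvable word problem, but there is no finitely presented $\Gamma\ge G$ such that $(G,G)\le(\Gamma,\Gamma)$ is tight.
\end{proposition}

\begin{proof}
Suppose three normal subgroups of a group have all pairwise intersections equal to $N_0$ and all pairwise products equal to $N$. Then $N/N_0$ is abelian, since modulo $N_0$ each of the three commutes with the other two and so is central in $N/N_0$.

Let $A$ be the base group of $G$. Using the two coordinate axes and the diagonal of $\Z^2$, we find such a triple in $G$ for $(N_0,N)=(\{1\},A)$, and another for $(N_0,N)=(A,G)$. Suppose $(G,G)\le(\Gamma,\Gamma)$ is tight, and let $\overline A$ be the normal closure of $A$ in $\Gamma$. Transporting the triples along the lattice isomorphism shows that $\overline A$ and $\Gamma/\overline A$ are abelian. So $G\overline A$ is a normal subgroup containing $G$, and hence equals $\Gamma$. Now $A$ is normalized by both $G$ and $\overline A$, so $\overline A=A$ and $\Gamma=G$. But $G$ is not finitely presented, for instance by \cite[Theorem~1.1]{cornulier06}, since $\Z^2$ has infinitely many orbits on $\Z^2\times\Z^2$.
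\end{proof}

For many relatively simple groups, on the other hand, no extra normal subgroup is needed.

\begin{corollary}
Let $G$ be a recursively presented group with a largest proper normal subgroup $K$, and suppose that the words representing elements of $K$ are recursively enumerable. Then $G$ embeds in a finitely presented group $\Gamma$ such that intersection with $G$ is a bijection from all normal subgroups of $\Gamma$ to all normal subgroups of $G$.
\end{corollary}

\begin{proof}
Fix $g\in G\setminus K$. A word lies outside $K$ if and only if its normal closure contains $g$, which is recursively enumerable. So $G/K$ has solvable word problem, and we apply Theorem~\ref{thrm:main} to the action on $G/K$.
\end{proof}

Our results also pass to quotients, which need not be recursively presented.

\begin{corollary}
There is a single finitely presented group $\Gamma$ such that every countable group $Q$ embeds in a quotient of $\Gamma$ whose proper normal subgroups correspond bijectively, by intersection, to the normal subgroups of $Q$.
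\end{corollary}

\begin{proof}
Apply Corollary~\ref{cor:higman} to the free group $G$ of countably infinite rank. If $Q=G/N$, take the quotient of $\Gamma$ by the proper normal subgroup that meets $G$ in $N$.
\end{proof}

\subsection{Questions}

When $K=\{1\}$ and $G$ is finitely generated, \cite{openai_simple} provides a simple overgroup of type $\F_\infty$. Our argument stops at finite presentability, since Proposition~\ref{prop:factor} only accounts for the relations of $U$.

\begin{question}\label{quest:Finfty}
Can the group $\Gamma$ in Corollary~\ref{cor:higman} always be taken of type $\F_\infty$, or at least of type $\F_3$?
\end{question}

For finitely generated $G$, the proof of Corollary~\ref{cor:bh} shows that a bijection as in Theorem~\ref{thrm:main} can exist only if the set of words outside $K$ is recursively enumerable. Kernels of computable actions have this property, and we do not know whether it is sufficient.

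\begin{question}
Let $G$ be finitely generated and recursively presented, and let $K$ be a normal subgroup with recursively enumerable complement. Does $G$ embed in a finitely presented group whose proper normal subgroups correspond bijectively, by intersection, to $\Norm(G,K)$?
\end{question}

\end{document}
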